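# Stable responses and the echo state threshold in large random recurrent neural networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** The echo index counts the stable responses of a recurrent neural network (RNN) to an input sequence. We determine these responses for large Gaussian networks, at every gain and for all bounded input sequences at once. A response that is stable on a time scale independent of the network size exists if and only if the mean-field Lyapunov exponent of the input is negative. It is then unique, and it attracts all initial conditions outside an exponentially small volume. If large input values also recur, however rarely, the network has the echo state property. When the exponent is positive, the dynamics expand at every point of phase space. With output feedback, whatever the training, every such stable response is determined by its outputs. The main tool is a theorem showing that every non-expanding trajectory obeys mean-field theory, even if its initial condition is chosen with full knowledge of the weights.

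*Keywords:* Nonautonomous dynamical systems, Recurrent neural networks, Echo state property, Echo index, Mean-field theory, Multistability.

## 1. Introduction

In reservoir computing, a signal drives a large random RNN and only a readout is trained. For this to work, the response to the signal must be reproducible. The usual requirement is the *echo state property* (ESP) of Jaeger [2], which asks that the input history determine the state. Whether it holds depends on the input as well as on the weights [3, 4], and reservoirs are often run successfully with spectral radius well above one.

Ceni, Ashwin, Livi and Postlethwaite [1] refined the ESP to an *echo index*, the number of coexisting stable responses. They showed that small inputs preserve the stable equilibria of the undriven network and that very large inputs force index 1. The range in between is the one that matters in practice, and little is proved there [5]. For a random reservoir, the singular value criterion of [2] stops at spectral radius $1/2$. The large-input criteria of [1, 4] need every neuron to saturate, which takes an amplitude growing with the network size. The estimate of [6] concerns a fixed pair of states.

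Mean-field theory proposes an answer. Building on [7, 8, 9], Massar and Massar [10] and Wainrib and Galtier [11] computed a Lyapunov exponent from a scalar recursion driven by the input, and argued that its sign decides local stability. The derivation treats the state as independent of the weights, and [11] leaves open that many attractors coexist. Rigorous mean-field limits [12, 13], recently reviewed in [14], concern a bounded time interval and initial conditions drawn independently of the weights. A stable response is defined for all time and is a function of the weights. Those limits therefore neither construct one nor exclude others with small basins.

Here we prove that the mean-field criterion is exact and that it misses no stable response. Stability is always meant on a time scale that is arbitrary but does not grow with the number of neurons. The central step is to show that *every* trajectory that does not expand has the Gaussian statistics of mean-field theory. We surround the trajectory by a thin tube of noisy paths and close the tube into a loop at a near-recurrence. Averaging over the weights then bounds the distance of the trajectory from Gaussian statistics by the entropy cost of the loop, which can be made arbitrarily small. The averaged path density is the one used in [12, 13]. The loop plays the role that the Kac–Rice formula plays for equilibria [16].

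The paper is organised as follows. Section 2 introduces the model and the exponent, and Section 3 the notion of a typical trajectory. Section 4 contains the main results:

1. Theorem 4.2 shows that non-expanding trajectories are typical.
2. Theorem 4.3 gives the exact condition for a stable response, and its uniqueness.
3. Theorem 4.4 gives the ESP up to the mean-field threshold for inputs with occasional large values.
4. Theorem 4.5 gives expansion at every state beyond the threshold.
5. Corollary 4.6 describes multistability in trained networks with output feedback.

Section 5 gives examples, and Section 6 states what remains open. Three lemmas on Gaussian matrices are proved in the appendices.

## 2. Nonautonomous dynamics of random recurrent neural networks

### 2.1. Random networks

We consider the network

$$x_k=\phi(h_k),\qquad h_k=Wx_{k-1}+Bu_k, \tag{1}$$

with $\phi=\tanh$ acting componentwise, states in $X=[-1,1]^N$ and inputs $u_k\in\mathbb R^m$. The entries of $W$ are $\mathcal N(0,g^2/N)$, those of $B$ are $\mathcal N(0,1)$, and all are independent. The gain $g>0$ is the limiting spectral radius, and our interest is mainly in $g>1$. A Gaussian bias corresponds to a constant input coordinate. Constants may depend on $g$ and $m$, but never on $N$.

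We write $\Phi_{j,k}$ for the map $x_j\mapsto x_k$, and $\mathcal U_R$ for the set of sequences $\mathbf u$ with $|u_k|\le R$ for all $k\in\mathbb Z$. On $\mathbb R^N$ we use $\langle x,y\rangle=N^{-1}\sum_i x_iy_i$ and the associated norm. For a matrix, $\|A\|$ is the operator norm and $\|A\|_2^2=N^{-1}\operatorname{tr}A^TA$.

A statement about the weights holds *with overwhelming probability* (w.o.p.) if, for some $c>0$, its probability is at least $1-e^{-cN}$ for all large $N$. Put $\kappa=3g+2$. The event

$$\Omega_N=\{\|W\|\le\kappa,\ \ \|Bu\|\le\kappa|u|\text{ for all }u\}$$

holds w.o.p., and we work on it throughout. We use standard concentration inequalities [17] and standard properties of the relative entropy $\mathrm{KL}$ [18].

### 2.2. Stable responses

An *entire solution* is a sequence satisfying (1) for all $k\in\mathbb Z$. The network has the ESP for $\mathbf u$ if there is exactly one [4]. It has echo index $j$ if $j$ uniformly separated, uniformly attracting entire solutions attract almost all of $X$; see [1] for details.

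**Definition 2.1.** An entire solution $\mathbf x$ is *$n$-stable* if $\|D\Phi_{k,k+n}(x_k)\|\le\frac12$ for all $k$. It is *$(n,\rho)$-stable* if this bound holds on the closed ball of radius $\rho$ about each $x_k$.

Every uniformly linearly stable solution is $n$-stable for some $n$. For bounded inputs, every $n$-stable solution is uniformly attracting in the sense of [1]. Note that $n$-stability assumes nothing about the size of the basin.

### 2.3. The mean-field exponent

With $Z$ a standard Gaussian, let

$$Q(v)=g^2\,\mathbb E\,\phi(\sqrt vZ)^2,\qquad \chi(v)=g^2\,\mathbb E\,\phi'(\sqrt vZ)^2 .$$

The variance recursion of [10, 11] is

$$v_{k+1}=Q(v_k)+|u_{k+1}|^2. \tag{2}$$

**Lemma 2.2.** Let $v_-=\max(g^2-1,0)/(4g^2)$.

(i) $Q$ is increasing, strictly concave and Lipschitz. The function $\chi$ is strictly decreasing and Lipschitz, and $\chi(v)\le g^2\min(1,v^{-1/2})$. If $g>1$, then $Q(v_-)>v_-$.

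(ii) There are $\epsilon_k\to0$, independent of the input, such that two solutions of (2) with $v_1,v_1'\ge v_-$ satisfy $|v_k-v_k'|\le\epsilon_k$ for $k\ge2$.

(iii) If $(G,G')$ is a centred Gaussian pair with both variances within $\delta$ of $v$, then
$$\|\phi(G)-\phi(G')\|_{L^2}\le g^{-1}\chi(v)^{1/2}\,\|G-G'\|_{L^2}+4\sqrt\delta .$$

**Proof.** (i) We have $Q'(v)=g^2\,\mathbb E[Z^2F(\sqrt vZ)]$, where $F(h)=\phi(h)\phi'(h)/h\in(0,1]$ decreases strictly in $|h|$. The function $\phi'^2$ decreases strictly in $|h|$, has bounded second derivative, and has integral $4/3$. Finally, $\phi(h)^2\ge h^2-\frac23h^4$ gives $Q(v)\ge g^2(v-2v^2)$.

(ii) After one step the difference $d$ is at most $g^2$. If $g\le1$, concavity bounds the next difference by $Q(d)$, and the iterates of $Q$ tend to zero. If $g>1$, both solutions stay in $[v_-,\infty)$. On this interval $vQ'(v)/Q(v)\le\theta<1$, by strict concavity and because $vQ'(v)\to0$ at infinity. So $|\log(v_k/v_k')|$ contracts by $\theta$ at each step, and $|v_{k+1}-v_{k+1}'|\le g^2|\log(v_k/v_k')|$.

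(iii) Moving each variable by at most $\sqrt\delta$ in $L^2$ makes both variances equal to $v$. Let $\varrho$ be their correlation and $c_j$ the Hermite coefficients of $\phi(\sqrt v\,\cdot)$. The squared distance between the images is then
$$2\sum_j c_j^2(1-\varrho^j)\le2(1-\varrho)\sum_j jc_j^2=2(1-\varrho)\,v\,\chi(v)/g^2. \qquad\square$$

From now on, $v_k=v_k(\mathbf u)$ is the largest entire solution of (2). It is the decreasing limit, as $j\to-\infty$, of the solutions started from $g^2+|u_j|^2$ at time $j$. It satisfies $v_k\ge v_-$ and is nondecreasing in each $|u_j|$. Put $\chi_k=\chi(v_k)$ and

$$\Lambda^+(\mathbf u)=\lim_{n\to\infty}\ \sup_k\ \frac1{2n}\sum_{t=k+1}^{k+n}\log\chi_t .$$

Define $\Lambda^-$ in the same way with an infimum. The two agree for periodic inputs. For i.i.d. inputs we also use $\Lambda=\frac12\mathbb E\log\chi_0$. Let

$$\mathcal S_{R,n}=\{\mathbf u\in\mathcal U_R:\ \chi_{k+1}\cdots\chi_{k+n}\le\tfrac12\ \ \forall k\},\qquad \mathcal C_{R,n}=\{\mathbf u\in\mathcal U_R:\ \chi_{k+1}\cdots\chi_{k+n}\ge2\ \ \forall k\}.$$

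An input in $\mathcal U_R$ has $\Lambda^+<0$ exactly when it lies in some $\mathcal S_{R,n}$, and $\Lambda^->0$ exactly when it lies in some $\mathcal C_{R,n}$.

## 3. Typical trajectories

We consider $r\in\{1,2\}$ trajectories $x^a$, $1\le a\le r$, driven by the same input.

**Definition 3.1.** The trajectories are *$\eta$-typical at time $k$* if the empirical law of the $N$ points $(h^a_{k,i})_a\in\mathbb R^r$ is within $\eta$, in the bounded Lipschitz metric, of the centred Gaussian law with covariance $g^2\langle x^a_{k-1},x^b_{k-1}\rangle+|u_k|^2$.

For one trajectory, the empirical counterparts of $v_k$ and $\chi_k$ are

$$\hat v_k=g^2\|x_{k-1}\|^2+|u_k|^2,\qquad \hat\chi_k=g^2\|\phi'(h_k)\|^2 .$$

For two trajectories, $\hat\chi_k$ denotes the larger of the two values. If $\mathbf u\in\mathcal U_R$, then $\|h_k\|\le H:=\kappa(1+R)$. Hence $\chi_k,\hat\chi_k\in[c_R,g^2]$ for some $c_R>0$. Put $q_-=v_-/g^2\le1/16$.

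**Lemma 3.2.** Given $\delta>0$ and $n$, there are $L$ and $\eta>0$ such that the following hold for every input and all trajectories that are $\eta$-typical at times $1,\dots,k$, where $k\ge L$.

(i) $\hat\chi_k\ge\chi_k-\delta$.

(ii) If $\|x_0\|^2\ge q_-$, then $\|x_t\|^2\ge q_-$ for $0\le t\le k$, and $|\hat v_k-v_k|+|\hat\chi_k-\chi_k|\le\delta$.

(iii) If $r=2$, both $\|x^a_0\|^2\ge q_-$, and $\mathbf u\in\mathcal S_{R,n}$ for some $R$, then $\|x^1_k-x^2_k\|\le\delta$.

**Proof.** Typicality gives $g^2\|x_t\|^2=Q(\hat v_t)+O(\eta)$ and $\hat\chi_t=\chi(\hat v_t)+O(\eta)$. So $\hat v$ solves (2) up to errors $O(\eta)$. The bound $\|x_t\|^2\ge q_-$ persists for small $\eta$, by Lemma 2.2(i). Over the last $L$ steps, $\hat v$ stays within $C_L\eta$ of an exact solution. Lemma 2.2(ii) now gives (ii), and also (i) since $Q$ increases and $\chi$ decreases.

For (iii), let $d_t=\|x^1_t-x^2_t\|$. By (ii) and Lemma 2.2(iii), after a bounded time we have $d_t\le\chi_t^{1/2}d_{t-1}+\delta'$, with $\delta'$ as small as we wish. Iterating this and using $\mathbf u\in\mathcal S_{R,n}$ proves the claim. $\square$

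The next two lemmas concern initial conditions that do not depend on the weights. They are proved in Appendix A. Let $\mathbf 1=(1,\dots,1)$.

**Lemma 3.3.** Fix $R,T,\eta$. Start two trajectories from deterministic points of $X$, possibly at different times in $[0,T]$. W.o.p., for all $\mathbf u\in\mathcal U_R$, each is $\eta$-typical at all later times up to $T$, and so is the pair once both have started. The probability bound is uniform in the two points.

**Lemma 3.4.** Let $\varepsilon\in(0,1)$. For every sufficiently large $p$ there are $\rho>0$ and $L$ with the following property. For all $R$ and $s\ge L$, w.o.p., every input with $|u_1|,\dots,|u_{s+p}|\le R$ satisfies

$$\|D\Phi_{s,s+p}(z)\|^2\le\prod_{t=s+1}^{s+p}(\chi_t+\varepsilon)\qquad\text{whenever }\|z-\Phi_{0,s}(\mathbf 1)\|\le\rho .$$

The last lemma applies to all trajectories. It is proved in Appendix B.

**Lemma 3.5.** Fix $n$ and $\beta,\varepsilon>0$. W.o.p., for all diagonal matrices $D_1,\dots,D_n$ with entries in $[0,1]$, the matrix $J=WD_n\cdots WD_1$ and the number $\Pi=\prod_tg^2\|D_t\|_2^2$ satisfy

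$$\frac1N\sum_i\big|(JJ^T)_{ii}-\Pi\big|\le\varepsilon,\qquad \frac1N\log\det(I+\beta J^TJ)\le\varepsilon+\frac1n\int_0^{n\beta\Pi}\frac{\log(1+z)}z\,dz .$$

The first bound, used with $D_1=I$, shows that w.o.p. every trajectory satisfies

$$\Big|\,\|D\Phi_{k,k+n}(x_k)\|_2^2-\hat\chi_{k+1}\cdots\hat\chi_{k+n}\Big|\le\varepsilon . \tag{3}$$

## 4. Theoretical results

### 4.1. An entropy inequality for arbitrary trajectories

Fix $R$ and $r$. To $r$ trajectories on $\{0,\dots,T\}$ we associate their input word $u=(u_1,\dots,u_T)$ and the empirical law $\mu$ of the $N$ rows $(x^a_{0,i},h^a_{1,i},\dots,h^a_{T,i})_a$. The pair $(\mu,u)$ lies in the space $\mathcal M_T$ defined by $|x_0^a|\le1$, $\mathbb E_\mu(h^a_t)^2\le H^2$ and $|u_t|\le R$. This space is compact in the weak topology.

Call $(\mu,u)\in\mathcal M_T$ *attainable* if every neighbourhood $\mathcal O$ of it satisfies

$$\limsup_{N\to\infty}\frac1N\log\mathbb P\big(\Omega_N\text{ holds and some trajectories give a point of }\mathcal O\big)=0 .$$

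Attainable points form a closed set, and their truncations to shorter times are attainable. By compactness, a closed set containing no attainable point is w.o.p. avoided by all trajectories.

For $(\mu,u)\in\mathcal M_T$, put $x^a_t=\phi(h^a_t)$ and

$$\xi^a_t=(g\,x^a_{t-1},u_t)\in L^2(\mu)\oplus\mathbb R^m,\qquad \hat\chi_t=g^2\max_a\mathbb E_\mu\,\phi'(h_t^a)^2,\qquad \Pi_{s,t}=\hat\chi_s\cdots\hat\chi_{t-1}.$$

Let $K^{ab}_{tt'}$ be the inner product of $\xi^a_t$ and $\xi^b_{t'}$. Both $K$ and $\hat\chi$ are continuous on $\mathcal M_T$. Mean-field theory predicts that $h$ has law $\mathcal N(0,K)$.

**Proposition 4.1.** For each $\varepsilon\in(0,1]$ there is $C_\varepsilon$, independent of $T$, with the following property. Let $(\mu,u)\in\mathcal M_T$ be attainable, let $1\le s<T$ and $\sigma>0$, and put

$$b_t=C_\varepsilon\,\sigma^2\,\Pi_{s,t}\,(1+t-s)^{-2}.$$

There are a random vector $Y=(Y^a_t)_{s<t\le T}$, coupled with $h\sim\mu$, and a covariance matrix $K'$ such that

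$$\mathbb E(Y^a_t-h^a_t)^2\le b_t,\qquad |K'^{ab}_{tt'}-K^{ab}_{tt'}|\le b_t^{1/2}+b_{t'}^{1/2}+b_t, \tag{4}$$

$$\mathrm{KL}\big(\operatorname{law}Y\,\|\,\mathcal N(0,K')\big)\le\varepsilon+\sum_{t=s}^Tb_t+\frac A{\sigma^2}. \tag{5}$$

One may take $A=H^2$. For any $s'\in(s,T]$ one may instead take $A=C\max_a|\xi^a_s-\xi^a_{s'}|^2+b_{s'}$, where $C$ depends only on $g$.

**Proof.** Along a subsequence of $N$ there are events $E_N\subset\Omega_N$ of probability $e^{-o(N)}$ on which some trajectories give a point $(\mu^N,u^N)$ within $o(1)$ of $(\mu,u)$. Select these trajectories measurably as functions of $\omega=(W,B)$. For each fixed tolerance, Lemma 3.5 fails with exponentially small probability. We may therefore assume that its finitely many instances used below hold on $E_N$ with tolerance $o(1)$.

Steps 1 and 2 are carried out independently for each trajectory, and we omit the index $a$ there.

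*Step 1: a shrinking tube.* Let $D_t=\operatorname{diag}\phi'(h_t)$ and

$$J_{t,t'}=\Pi_{t,t'}^{-1/2}\,WD_{t'-1}\cdots WD_t,\qquad J_{t,t}=I .$$

Take a large integer $\ell$. For $s\le t\le T$, put

$$j_t=\ell+t-s,\qquad n_t=\lceil j_t^{3/2}\rceil,\qquad \sigma_t^2=\sigma^2\,\Pi_{s,t}\,(\ell/j_t)^{12},$$

$$\Sigma_t=\Big(I+\sum_n n^{12}J_{t,t+n}^TJ_{t,t+n}\Big)^{-1},$$

where $n$ runs over those of $n_t,2n_t,4n_t,\dots$ with $t+n\le T$. Given $\omega$, take independent vectors $Z_t\sim\mathcal N(0,\Sigma_t)$ and define

$$e_s=\sigma Z_s,\qquad e_{t+1}=WD_te_t+\sigma_{t+1}Z_{t+1},\qquad Y_t=h_t+e_t\in\mathbb R^N .$$

Thus the noise is suppressed in the few directions in which it would persist. This costs little entropy. Indeed, $\log\det(I+\cdot)$ is subadditive on positive semidefinite matrices, so Lemma 3.5 gives

$$\frac1N\mathrm{KL}\big(\mathcal N(0,\Sigma_t)\,\|\,\mathcal N(0,I)\big)\le\frac1{2N}\log\det\Sigma_t^{-1}\le C\sum_{i\ge0}\frac{\log^2(2^in_t)}{2^in_t}+o(1).$$

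The right side is summable over $j_t\ge\ell$. Fix $\ell=\ell(\varepsilon)$ so that

$$\frac1N\sum_t\mathrm{KL}\big(\mathcal N(0,\Sigma_t)\,\|\,\mathcal N(0,I)\big)\le\frac\varepsilon4+o(1). \tag{6}$$

Next,

$$\operatorname{Cov}(e_{t'})=\sigma^2\,\Pi_{s,t'}\sum_{t=s}^{t'}(\ell/j_t)^{12}\,J_{t,t'}\Sigma_tJ_{t,t'}^T .$$

There are two kinds of terms.

- If $t'-t<n_t$, then $j_{t'}\le3j_t^{3/2}$, so $j_t^{-12}\le3^8j_{t'}^{-8}$. We use $\Sigma_t\le I$.
- Otherwise, let $n$ be the largest number $2^in_t\le t'-t$. Then $j_{t'}\le4n$ and $J_{t,t+n}\Sigma_tJ_{t,t+n}^T\le n^{-12}I$. Hence $J_{t,t'}\Sigma_tJ_{t,t'}^T\le(4/j_{t'})^{12}J_{t+n,t'}J_{t+n,t'}^T$.

The sum has at most $j_{t'}$ terms. By Lemma 3.5, all but $o(N)$ diagonal entries of each matrix $JJ^T$ above are at most 2. All entries are bounded independently of $N$. Writing $e_t^2$ for the componentwise square, we obtain

$$\mathbb E\|e_t\|^2\le\alpha_t+o(1),\qquad \mathbb E\|e_t^2\|^2\le3\alpha_t^2+o(1),\qquad \alpha_t:=C_\ell\,\sigma^2\,\Pi_{s,t}\,j_t^{-7}. \tag{7}$$

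*Step 2: closing the loop.* Let $\mathsf q_\omega$ be the density of $(Y_s,\dots,Y_T)$ given $\omega$. Let $\mathsf n_\sigma$ be the density of $\mathcal N(0,\sigma^2I)$, and define

$$\mathsf p_\omega(Y)=\mathsf n_\sigma(Y_s-Y_{s'})\prod_{t=s+1}^T\mathsf n_{\sigma_t}\big(Y_t-W\phi(Y_{t-1})-Bu_t\big).$$

This is a positive function, though not necessarily a probability density. For the choice $A=H^2$, replace $Y_{s'}$ by $0$ here and below.

We have $Y_{t+1}-W\phi(Y_t)-Bu_{t+1}=\sigma_{t+1}Z_{t+1}-\Theta_t$, where

$$\Theta_t=W\big(\phi(h_t+e_t)-\phi(h_t)-D_te_t\big)+B(u_{t+1}-u^N_{t+1}).$$

Given $\omega$, the vector $\Theta_t$ is independent of $Z_{t+1}$. Therefore $N^{-1}\int\mathsf q_\omega\log(\mathsf q_\omega/\mathsf p_\omega)$ equals the left side of (6) plus

$$\sum_{t=s}^{T-1}\frac{\mathbb E\|\Theta_t\|^2}{2\sigma_{t+1}^2}+\frac{\mathbb E\|Y_s-Y_{s'}\|^2-\mathbb E\|e_s\|^2}{2\sigma^2}.$$

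By (7), $|\phi''|\le1$ and $\hat\chi_t\ge c_R$, the $t$-th term of the sum is at most

$$\kappa^2\alpha_t^2/\sigma_{t+1}^2+o(1)\le C_\ell'\,\sigma^2\,\Pi_{s,t}\,j_t^{-2}+o(1).$$

If $Y_{s'}$ is replaced by $0$, the last numerator is $\|h_s\|^2\le H^2$. Otherwise, since $e$ is centred and $\mathbb E\|e_s\|^2\le\sigma^2$, it is at most

$$\|h_s-h_{s'}\|^2+\alpha_{s'}+2\sigma\alpha_{s'}^{1/2}+o(1)\le C|\xi_s-\xi_{s'}|^2+\tfrac\varepsilon2\sigma^2+(1+\tfrac2\varepsilon)\alpha_{s'}+o(1).$$

Now let $\mathsf q_\omega$ and $\mathsf p_\omega$ denote the products over the $r\le2$ trajectories, and let $\mathcal B$ be the right side of (5). For $C_\varepsilon$ large enough we have shown that

$$\int\mathsf q_\omega\log(\mathsf q_\omega/\mathsf p_\omega)\le N\mathcal B+o(N)\quad\text{uniformly on }E_N. \tag{8}$$

*Step 3: averaging over the weights.* For $s<t,t'\le T$, put

$$K(Y)^{ab}_{tt'}=g^2\langle\phi(Y^a_{t-1}),\phi(Y^b_{t'-1})\rangle+u_t\cdot u_{t'}+\sigma_t^2\,\delta_{tt'}\delta_{ab}.$$

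These matrices lie in a compact set of positive definite matrices. Given $\omega$, the covariance of $Y$ has bounded operator norm. So the entries of $K(Y)$ have conditional variance $O(1/N)$, by the Gaussian Poincaré inequality.

Partition the compact set into $e^{o(N)}$ cells of vanishing diameter. Keep only the part of $E_N$ on which $\mathbb E[K(Y)\mid\omega]$ lies in the most likely cell, and pass to a subsequence. Then $\mathbb P(E_N)=e^{-o(N)}$ still holds. Moreover, under $\bar{\mathsf q}=\mathbb E[\mathsf q_\omega\mid E_N]$, the matrix $K(Y)$ converges in $L^2$ to a deterministic $K'$.

Let $\bar{\mathsf p}=\mathbb E\,\mathsf p_\omega$ be the unconditioned average. Then $\bar{\mathsf p}\ge\mathbb P(E_N)\,\mathbb E[\mathsf p_\omega\mid E_N]$. Convexity of $(q,p)\mapsto q\log(q/p)$ and (8) give

$$\int\bar{\mathsf q}\log(\bar{\mathsf q}/\bar{\mathsf p})\le N\mathcal B+o(N). \tag{9}$$

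For fixed $Y$, the function $\mathsf p_\omega(Y)$ factorises over the rows of $(W,B)$, which are independent Gaussian vectors. Writing $\gamma_K$ for the density of $\mathcal N(0,K)$, we get exactly

$$\bar{\mathsf p}(Y)=\prod_{i=1}^N\mathsf n_\sigma(Y_{s,i}-Y_{s',i})\ \gamma_{K(Y)}\big((Y_{t,i})_{t>s}\big).$$

We have $|\log\gamma_{K(Y)}(y)-\log\gamma_{K'}(y)|\le C'|K(Y)-K'|(1+|y|^2)$ with $C'$ independent of $N$. By Cauchy–Schwarz, replacing $K(Y)$ by $K'$ changes (9) by $o(N)$. After this replacement $\bar{\mathsf p}$ becomes $\nu^{\otimes N}$, where

$$\nu(y)=\mathsf n_\sigma(y_s-y_{s'})\,\gamma_{K'}\big((y_t)_{t>s}\big).$$

This $\nu$ is a probability density, and its marginal on the times $t>s$ is $\mathcal N(0,K')$.

Relative entropy with respect to a product is superadditive, and it is convex. So the law of a uniformly chosen row of $Y$ has relative entropy at most $\mathcal B+o(1)$ with respect to $\nu$. Discard the time $s$, and take a weak limit jointly with the same row of $(x_0,h)$. Lower semicontinuity gives (5). The bounds (4) follow from (7), after enlarging $C_\varepsilon$. $\square$

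### 4.2. Non-expanding trajectories are typical

**Theorem 4.2.** Given $R$, $M\ge1$ and $\eta>0$, there is $T_0$ such that for every $T\ge T_0$ the following holds w.o.p. Take any one or two trajectories, with any initial conditions in $X$ and any common input in $\mathcal U_R$. If

$$\hat\chi_1\cdots\hat\chi_k\le M\quad\text{for all }k\le T,$$

then they are $\eta$-typical at time $T$.

**Proof.** Suppose not. Then there are $T_n\to\infty$ and attainable points $(\mu^n,u^n)\in\mathcal M_{T_n}$ with $\Pi_{1,t}\le M$ for all $t\le T_n$, such that the law of $h_{T_n}$ is at distance at least $\eta$ from $\mathcal N(0,K_{T_nT_n})$. Along a subsequence they converge, on each bounded time interval, to a pair $(\mu,u)$ with infinite horizon. Its truncations are attainable, and $\Pi_{1,t}\le M$ for all $t$. We shall find a near-recurrence of $\mu$ at which the loop closes cheaply.

*Step 1: absolute continuity.* Apply Proposition 4.1 to the truncations of $\mu$, with $s=\sigma=\varepsilon=1$ and $A=H^2$. Then $b_t\le Ct^{-2}$, and (5) is bounded uniformly in $T$. Let $T\to\infty$ along a subsequence. Relative entropy is jointly lower semicontinuous, and on a countable product it is the supremum over finite marginals. We obtain a process $Y$ coupled with $h$, and a centred Gaussian measure $\gamma$ with bounded covariance $K'$, such that

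$$\operatorname{law}Y=f\gamma,\qquad f\in L^1(\gamma).$$

Moreover $\mathbb E(Y^a_t-h^a_t)^2\to0$ and $K'_{tt'}-K_{tt'}\to0$ as $t,t'\to\infty$.

*Step 2: recurrence.* Since $\Pi_{1,t}$ is positive and bounded, there are times $s_j\to\infty$ with

$$\Pi_{s_j,t}\le2\quad\text{for all }t\ge s_j. \tag{10}$$

Pass to a subsequence such that, for all $i\ge0$ and all $a$, as $j\to\infty$:

- $u_{s_j+i}$ converges, and $\hat\chi_{s_j+i}\to\bar\chi_i$;
- the coordinate function $Y^a_{s_j+i}$ converges weakly in $L^2(\gamma)$ to some $\bar Y^a_i$;
- $\mathbb E_\gamma(Y^a_{s_j+i}-\bar Y^a_i)^2\to\Delta^a_i$.

The numbers $\Delta_i^a$ are bounded. We drop $a$ and write $\operatorname{Lim}$ for $\lim_{j\to\infty}\lim_{j'\to\infty}$. Weak convergence and Step 1 give

$$2\Delta_i=\operatorname{Lim}\mathbb E_\gamma(Y_{s_j+i}-Y_{s_{j'}+i})^2=\operatorname{Lim}|\xi_{s_j+i}-\xi_{s_{j'}+i}|^2. \tag{11}$$

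Under $\gamma$ all these variables are jointly Gaussian. In the limit $\operatorname{Lim}$, the two differences $Y_{s_j+i}-\bar Y_i$ and $Y_{s_{j'}+i}-\bar Y_i$ therefore become independent of each other, of $\bar Y_i$, and of any finite set of coordinates. Approximate $f$ in $L^1(\gamma)$ by bounded continuous functions of finitely many coordinates. It follows that, under $f\gamma$, the pair $(Y_{s_j+i},Y_{s_{j'}+i})$ converges in law to

$$\big(\bar Y_i+\Delta_i^{1/2}Z,\ \ \bar Y_i+\Delta_i^{1/2}Z'\big).$$

Here $\bar Y_i$ has its law under $f\gamma$, and $Z,Z'$ are standard Gaussians independent of it and of each other. By Step 1, the pair $(h_{s_j+i},h_{s_{j'}+i})$ has the same limit. In particular $\mathbb E\bar Y_i^2\le H^2$.

Now use (11) at $i+1$, the definition of $\xi$, and the Gaussian Poincaré inequality:

$$\Delta_{i+1}=g^2\,\mathbb E\operatorname{Var}_Z\phi(\bar Y_i+\Delta_i^{1/2}Z)\le g^2\Delta_i\,\mathbb E\,\phi'(\bar Y_i+\Delta_i^{1/2}Z)^2\le\bar\chi_i\Delta_i .$$

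Since $\phi$ is not affine, the deficit in the Poincaré inequality is a positive continuous function of $(\bar Y_i,\Delta_i)\in\mathbb R\times(0,\infty)$. Also $|\bar Y_i|\le2H$ with probability at least $3/4$. So for each $\delta>0$ there is $c(\delta)>0$ such that $\Delta_i\ge\delta$ implies $\Delta_{i+1}\le(1-c(\delta))\bar\chi_i\Delta_i$.

By (10), the products $\bar\Pi_i=\bar\chi_0\cdots\bar\chi_{i-1}$ are at most 2. Hence $\Delta_i\ge\delta$ can occur only finitely often. We conclude that

$$\Delta^a_i\to0\quad\text{and}\quad\Delta^a_i\le C\,\bar\Pi_i . \tag{12}$$

*Step 3: closing.* Fix $\varepsilon\in(0,1]$. For $i\ge1$, put

$$\sigma^2=\varepsilon^{-1}\big(\max_a\Delta^a_i+\bar\Pi_i/i\big),\qquad s=s_j+i,\qquad s'=s_{j'}+i .$$

By (12), $\sigma\to0$ as $i\to\infty$, and $\sigma^2\le C\bar\Pi_i/\varepsilon$. For $j$ large we have $\Pi_{s_j,s}\ge\bar\Pi_i/2$, and then (10) gives

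$$\sigma^2\,\Pi_{s,t}\le\min\big(4C/\varepsilon,\ \sigma^2g^{2(t-s)}\big)\quad\text{for all }t\ge s .$$

By dominated convergence we can fix $i$ so that $\sum_{t\ge s}b_t<\varepsilon$ for all large $j$. Using (11), we then fix $j$, and after it $j'$, so that

$$\sum_{t\ge s}b_t<\varepsilon,\qquad \max_a|\xi^a_s-\xi^a_{s'}|^2<3\varepsilon\sigma^2,\qquad b_{s'}<\varepsilon\sigma^2 .$$

With these fixed $s,s',\sigma$, the three inequalities also hold for $(\mu^n,u^n)$ when $n$ is large. For the last two this is continuity. For the first, where the sum now stops at $T_n$, it is dominated convergence, because $\Pi_{s,t}\le Mc_R^{1-s}$ uniformly in $n$ and $t$.

Apply Proposition 4.1 to $(\mu^n,u^n)$. The right side of (5) is at most $C\varepsilon$, with $C$ independent of $\varepsilon$, and $b_{T_n}<\varepsilon$. By Pinsker's inequality and (4), the law of $h_{T_n}$ is at distance less than $\eta$ from $\mathcal N(0,K_{T_nT_n})$ once $\varepsilon$ is small. This is a contradiction. $\square$

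### 4.3. Existence and uniqueness of the stable response

**Theorem 4.3.** Fix $R$ and $n$. There are $p$ and $\rho,c,C>0$ such that the following hold w.o.p.

(i) Every $\mathbf u\in\mathcal S_{R,n}$ has a $(p,\rho)$-stable entire solution $\mathbf x^*(\mathbf u)$. There is a set $X_0\subset X$, independent of $\mathbf u$ and of relative volume at least $1-e^{-cN}$, such that
$$\|\Phi_{k,k+t}(x)-x^*_{k+t}\|\le C\,2^{-t/p}\qquad(x\in X_0,\ k\in\mathbb Z,\ t\ge0).$$

(ii) If $\mathbf u\in\mathcal U_R$ has an $n$-stable entire solution $\mathbf x$, then $\mathbf u\in\mathcal S_{R,n}$ and $\mathbf x=\mathbf x^*(\mathbf u)$.

Since $n$ is arbitrary, the number of stable responses of a large network is one if $\Lambda^+(\mathbf u)<0$, and zero if $\Lambda^+(\mathbf u)\ge0$.

**Proof.** (i) Choose $\varepsilon$ so that, on $\mathcal S_{R,n}$, every product of $n$ consecutive numbers $\chi_t+\varepsilon$ is at most $3/4$. Let $p\ge5n$ be a multiple of $n$ to which Lemma 3.4 applies, with radius $\rho_0$. Fix any $\delta\le\rho_0/(4\kappa)$, take $L$ large, and put $y_k=\Phi_{k-L,k}(\mathbf 1)$.

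The class $\mathcal S_{R,n}$ is shift-invariant. So Lemmas 3.2–3.4 give two facts w.o.p., for all its inputs and all $k$. First, $\|D\Phi_{k,k+p}\|\le\frac12$ on the closed ball $V_k$ of radius $\rho_0$ about $y_k$. Second,

$$\|\Phi_{k,k+j}(y_k)-y_{k+j}\|\le\delta\qquad\text{for }j=1\text{ and }j=p .$$

Thus $\Phi_{k,k+p}$ contracts $V_k$ into $V_{k+p}$. Taking nested images gives a unique sequence $x^*_k\in V_k$ with $\Phi_{k,k+p}(x^*_k)=x^*_{k+p}$ for all $k$. The balls of radius $2\delta$ are also mapped into one another, so

$$\|x^*_k-y_k\|\le2\delta . \tag{13}$$

The point $\Phi_{k-1,k}(x^*_{k-1})$ is within $2\kappa\delta+\delta\le\rho_0$ of $y_k$, so these points form another such sequence. By uniqueness, $\mathbf x^*$ is an entire solution. It is $(p,\rho)$-stable with $\rho=\rho_0/2$.

Let $x\in X$ be deterministic with $\|x\|^2\ge q_-$. By Lemmas 3.2 and 3.3, w.o.p. we have $\|\Phi_{k-L,k}(x)-y_k\|\le\delta$ for all inputs in the class and all $k$, with a probability bound uniform in $x$. The condition $\|x\|^2\ge q_-$ excludes an exponentially small fraction of $X$. Fubini's theorem and Markov's inequality now give $X_0$.

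(ii) We use only the weaker hypothesis

$$\|D\Phi_{k,k+n}(x_k)\|_2^2\le0.3\quad\text{for all }k. \tag{14}$$

By (3), every product of $n$ consecutive $\hat\chi_t$ is at most $1/3$. So the products over all intervals are at most $M=\max(1,g^{2n})$. By Theorem 4.2, $\mathbf x$ is $\eta$-typical at every time, for any prescribed $\eta$.

Among any $n$ consecutive times there is one with $\hat\chi_t<1$. At that time $\|x_t\|^2\ge q_-$, because $\phi'^2\ge1-2\phi^2$. Lemma 3.2(ii) therefore gives $|\hat\chi_k-\chi_k|\le\delta'$ for all $k$, for any prescribed $\delta'$. Taking $\delta'$ small gives $\mathbf u\in\mathcal S_{R,n}$.

The solution $\mathbf x^*(\mathbf u)$ is $p$-stable, so the same estimates apply to it. Hence the pair $(\mathbf x,\mathbf x^*)$ has $\hat\chi_k\le\chi_k+\delta'$, and for small $\delta'$ its products are again at most $M$. Theorem 4.2 with $r=2$ and Lemma 3.2(iii) give $\|x_k-x_k^*\|\le\rho$ for all $k$. By $(p,\rho)$-stability, $\|x_k-x^*_k\|\le2^{-j}\rho$ for every $j$. $\square$

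### 4.4. The ESP up to the mean-field threshold

Occasional large input values remove the exceptional set $X\setminus X_0$. They may be arbitrarily rare, and their amplitude does not depend on $N$.

**Theorem 4.4.** (i) For each $n$ there is $R_1$ such that, for all $R$ and $\ell$, the following holds w.o.p. If $\mathbf u\in\mathcal S_{R,n}$ and $|u_k|\ge R_1$ at least once in every $\ell$ consecutive steps, then the network has the ESP and echo index 1 for $\mathbf u$.

(ii) There is $R_0=R_0(g)$ with the following property. Let the inputs be i.i.d., independent of the weights, with $\mathbb P(|u_0|\ge R_0)>0$ and $\Lambda<\lambda<0$. Then, w.o.p., the network has the ESP for almost every input sequence. Moreover, almost surely, the Lipschitz constants of $\Phi_{-k,0}$ and $\Phi_{0,k}$ on $X$ are at most $e^{\lambda k}$ for all large $k$.

**Proof.** Let $|u|\ge a$. W.o.p., uniformly in $u$, we have $|(Bu)_i|\ge2\sqrt a$ outside a fraction $O(a^{-1/2})$ of the neurons. For $x\in X$ we have $|(Wx)_i|\le\sqrt a$ outside a fraction $\kappa^2/a$. So one such input maps $X$ to a set of diameter at most $d(a)$, where $d(a)\to0$ as $a\to\infty$. Write $y_t=\Phi_{0,t}(\mathbf 1)$.

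(i) Take $\varepsilon,p,\rho_0$ as in the proof of Theorem 4.3, and $L$ from Lemma 3.4. None of them depends on $R$. Choose $R_1$ with $d(R_1)\le\rho_0$. At some time $s\in(L,L+\ell]$, all of $\Phi_{0,s}(X)$ lies within $\rho_0$ of $y_s$. Applying Lemma 3.4 at times $s,s+p,\dots$ gives

$$\operatorname{Lip}\Phi_{0,T}\le\kappa^{L+\ell+p}\,2^{-\lfloor(T-L-\ell)/p\rfloor}\le\tfrac12$$

for a fixed large $T$. The same holds for all shifts of the input. So there is one entire solution, and it attracts $X$ uniformly.

(ii) Apply Lemma 3.4 with $\varepsilon=1/8$ to get $p_1,\rho_1,L_1$. Choose $R_0\ge8g^2$ with $d(R_0)\le\rho_1$. Then $\chi_t\le1/8$ whenever $|u_t|\ge R_0$. So a run of $jp_1+1$ such inputs, starting after time $L_1$, brings all trajectories within $2^{-j}\rho_1$ of $y$.

Next choose $\varepsilon$ with $\mathbb E\log(\chi_0+\varepsilon)<2\lambda$, and take $p,\rho,L$ from Lemma 3.4. Given $s$, let $\chi^0_t\ge\chi_t$ be computed with all inputs up to time $s$ replaced by zero. By Lemma 2.2(ii), $\chi^0_t-\chi_t\to0$ as $t\to\infty$. By the ergodic theorem, there is $M\ge1$ such that the event

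$$\prod_{t=s+1}^{s+i}(\chi^0_t+\varepsilon)\le M\quad\text{for all }i\ge1$$

has positive probability. It depends only on the inputs after time $s$.

Fix $j$ with $2^{-j}\rho_1M^{1/2}\le\rho$. Call $s$ *good* if this event holds and a run of length $jp_1+1$ ends at $s$. By independence this has positive probability. By ergodicity there is almost surely a first good time $S>L+L_1+jp_1+1$.

Fix $T$ and $R$, and take weights for which both instances of Lemma 3.4 hold up to time $T$. Suppose that $S\le\sqrt T$ and $|u_1|,\dots,|u_T|\le R$. By induction, all trajectories are within $\rho$ of $y$ at the times $S,S+p,\dots$ up to $T$. Hence

$$\log\operatorname{Lip}\Phi_{0,T}\le\tfrac12\sum_{t=1}^T\log(\chi_t+\varepsilon)+O(\sqrt T).$$

For all other inputs the left side is at most $T\log\kappa$. Choosing $T$ and then $R$ large, we find that w.o.p. the mean of $\log\operatorname{Lip}\Phi_{0,T}$ over the input is less than $\lambda T$.

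For fixed weights, successive blocks of length $T$ are i.i.d. The strong law gives the Lipschitz bounds. The pullback images of $X$ therefore shrink to a point at every time, which is the ESP. $\square$

### 4.5. Expansion beyond the threshold

**Theorem 4.5.** (i) Given $R$ and $n$, there is $c>0$ such that, for every sufficiently large $\ell$, w.o.p. all $\mathbf u\in\mathcal C_{R,n}$ satisfy

$$\min_{x\in X}\|D\Phi_{0,\ell}(x)\|_2\ge e^{c\ell}. \tag{15}$$

(ii) For bounded i.i.d. inputs with $\Lambda>0$, the same holds for all inputs outside a set whose probability tends to zero as $\ell\to\infty$.

**Proof.** Let $C_0$ bound $|\log\chi_t|$ and $|\log\hat\chi_t|$, and fix $\theta>0$. Call a time $k$ *bad* if $\sum_{t=k+1}^{k+T}\log\chi_t<\theta T$. We claim that, for $T$ large, the following holds w.o.p.: if $k$ is not bad, then every trajectory has $\sum_{t=k+1}^{k+j}\log\hat\chi_t>1$ for some $j\le T$.

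Otherwise, Theorem 4.2 with $M=e$ makes the trajectory $\eta$-typical on $[k+T_0,k+T]$. By Lemma 3.2(i), $\log\hat\chi_t\ge\log\chi_t-\theta/2$ on $[k+T_0+L,k+T]$. The sum up to $k+T$ is then at least $\theta T/2-2C_0(T_0+L)$, which exceeds 1 for large $T$. This proves the claim.

Starting at time $0$, advance by one step from each bad time and by $j$ steps from each other time. For every trajectory this gives

$$\sum_{t=1}^\ell\log\hat\chi_t\ge\frac\ell T-(C_0+1)\big(T+\#\{\text{bad }k\in[0,\ell)\}\big).$$

In case (i), take $\theta=(\log2)/(2n)$. For large $T$ there are no bad times.

In case (ii), take $\theta=\Lambda$. By Lemma 2.2(ii), $\log\chi_t$ is uniformly within $\Lambda/4$ of a function of finitely many recent inputs. Its mean is $2\Lambda$. By the bounded differences inequality, a time is bad with probability exponentially small in $T$. Fix $T$ so that this probability is below $1/(4T(C_0+1))$, and count bad times by the ergodic theorem.

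In both cases the sum is at least $\ell/(2T)$ for large $\ell$, and (3) gives (15). $\square$

**Remark.** Since $\|D\Phi_{0,\ell}\|\le\kappa^\ell$, the bound (15) means that a positive fraction of the $N$ singular values exceed $e^{c\ell/2}$. This holds at every point of phase space.

### 4.6. Multistability with output feedback

Now consider the trained network of [1], without leak:

$$x_k=\phi\big(Wx_{k-1}+W_{in}u_k+W_{fb}\,\psi(x_{k-1})\big). \tag{16}$$

Here $B=(W_{in},W_{fb})$ is Gaussian as before. The readout $\psi:\mathbb R^N\to\mathbb R^{N_o}$ is any $C^1$ map and may depend on the weights in any way. Every solution of (16) solves (1) for the *total input* $w_k=(u_k,\psi(x_{k-1}))$.

**Corollary 4.6.** Fix $R$, $n$ and $\rho>0$. W.o.p., the following hold simultaneously for all readouts and all inputs.

(i) Every $n$-stable entire solution of (16) with $\mathbf w\in\mathcal U_R$ has $\mathbf w\in\mathcal S_{R,n}$ and equals $\mathbf x^*(\mathbf w)$. In particular, two such responses to one input coincide if their outputs do.

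(ii) The number of $(n,\rho)$-stable entire solutions with $\mathbf w\in\mathcal U_R$ is bounded by a constant that does not depend on $N$, $\psi$ or $\mathbf u$.

**Proof.** (i) The $n$-step Jacobians of (16) and of (1) with input $\mathbf w$ differ by a matrix of rank at most $nN_o$. So the latter satisfies $\|D\Phi_{k,k+n}\|_2^2\le\frac14+nN_o\kappa^{2n}/N$. This gives (14), and the proof of Theorem 4.3(ii) applies.

(ii) Take $\delta\le\rho/8$ in (13). The point $y_k$ is a Lipschitz function of $L$ bounded input values, with a constant independent of $N$. So all possible states $x^*_k(\mathbf w)$ are covered by a bounded number of sets of diameter less than $\rho$. Two distinct $(n,\rho)$-stable solutions are more than $\rho$ apart at all sufficiently negative times, since otherwise contraction would make them equal. The bound follows. $\square$

Work on trained reservoirs has long used the principle that the feedback must suppress chaos [19, 20]. Part (i) proves this necessary condition for every training method. It also shows that the outputs $\mathbf z$ of each stable response solve the equation $z_k=\psi(x^*_k(\mathbf w))$ in $\mathbb R^{N_o}$, and that they determine the response.

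## 5. Examples

### 5.1. Inputs of fixed amplitude

Let $g>1$ and $|u_k|=a$ for all $k$. This includes every sequence switching between two values $\pm u$. Then $\Lambda^\pm=\frac12\log\chi(v)$, where $v$ is the largest root of $v=Q(v)+a^2$. At $a=0$, the strict Poincaré inequality gives $v=Q(v)<v\chi(v)$, so the exponent is positive. There is therefore a single critical amplitude, given by

$$a_c^2=v_c-Q(v_c),\qquad\chi(v_c)=1 .$$

For $a>a_c$ there is exactly one stable response, and for $a\le a_c$ there is none. For $a<a_c$ the expansion (15) holds. Expanding the integrals gives

$$a_c\sim\frac2{\sqrt3}(g-1)^{3/2}\quad(g\downarrow1),\qquad a_c\sim\frac{4g^2}{3\sqrt{2\pi}}\quad(g\to\infty).$$

### 5.2. White noise

Let the inputs be scalar and i.i.d. $\mathcal N(0,a^2)$ with $a>0$. The condition on large values in Theorem 4.4(ii) is then automatic. So, w.o.p., the network has the ESP almost surely for every pair $(g,a)$ with $\Lambda<0$.

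### 5.3. Storing a context

The context-dependent task in [1] needs two stable responses to the same input. Let $g>1$, $N_o=1$ and $a>a_c$. For every $\mathbf u\in\mathcal U_R$, the total inputs $\mathbf w^\pm=(\mathbf u,\pm a)$ lie in one class $\mathcal S_{R+a,n}$, by monotonicity. By (13), (A1) below and Gaussian integration by parts, $\langle W_{fb},x^*_k(\mathbf w^\pm)\rangle$ is as close as we wish to $\pm a\,\mathbb E\phi'(\sqrt{v_k}Z)$. These numbers are bounded away from zero.

Take $\psi(x)=aF(\langle W_{fb},x\rangle)$, where $F$ is smooth, $|F|\le1$, and $F$ equals the sign outside a small interval. Then $\psi$ is locally constant along $\mathbf x^*(\mathbf w^\pm)$, so both are stable solutions of (16).

Conversely, let $a\le a_c$ and $\mathbf u=0$. By monotonicity and Corollary 4.6, no readout with $|\psi|\le a$ gives any stable response. So feedback of amplitude $a$ can hold a binary context under all inputs in $\mathcal U_R$ if and only if $a>a_c$.

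## 6. Conclusions

The scalar recursion (2) decides whether a large random reservoir has a stable response, for every gain and every bounded input. The reservoir has no further stable responses hidden in small basins. When a trained network is multistable, its responses are distinguished by the signals that it feeds back.

Three limitations should be noted.

- Theorems 4.3(ii) and 4.5 fix the time scale before $N$ becomes large. They do not exclude attractors whose contraction time diverges with $N$. In particular, we have not proved that the ESP fails at fixed $N$ when $\Lambda>0$.
- For $g>1$ and inputs without large values, we do not know whether $X\setminus X_0$ contains unstable entire solutions.
- The proofs use Gaussian weights and neurons without leak. The corresponding statements for sparse or leaky reservoirs remain open.

## Appendix A. Initial conditions independent of the weights

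We use Gaussian conditioning, as in [15]. Call $y_1,\dots,y_d\in\mathbb R^N$ *adapted* if each $y_j$ is a measurable function of $B,Wy_1,\dots,Wy_{j-1}$. Orthonormalise them to $o_1,\dots,o_d$, choosing a new orthogonal unit vector measurably whenever $y_j$ lies in the span already obtained. Given $B$ and $Wo_1,\dots,Wo_{j-1}$, the vector $Wo_j/g$ is standard Gaussian. So

$$\Gamma=(Wo_1/g,\dots,Wo_d/g,\,B)$$

has i.i.d. standard Gaussian entries. For $y$ in the span, $Wy+Bu=\Gamma a$, where $a\in\mathbb R^{d+m}$ is linear in $(y,u)$ and $|a|^2=g^2\|y\|^2+|u|^2$.

For $\varepsilon>0$ there is $c_\varepsilon>0$, *depending only on $\varepsilon$*, with the following property. Fix $d$, a radius $R'$, and a set $\mathcal I$ of at most $\varepsilon N/4$ neurons. For $N$ large in terms of $d,R',\varepsilon$, with probability at least $1-e^{-c_\varepsilon N}$, all $|a|,|a'|\le R'$ satisfy:

- **(A1)** The empirical law of the rows of $(\Gamma a,\Gamma a')$ is within $\varepsilon$ of the corresponding Gaussian law.
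- **(A2)** $\|\operatorname{diag}(\phi'(\Gamma a))\,\Gamma a'\|^2\le\big(\mathbb E\phi'(|a|Z)^2+\varepsilon\big)|a'|^2$.
- **(A3)** $N^{-1}\sum_{i\in\mathcal I}(\Gamma a')_i^2\le\varepsilon|a'|^2$.

For fixed $a,a'$ and a fixed test function, (A1) and (A2) follow from the Hoeffding and Bernstein inequalities, with exponents depending only on $\varepsilon$. Finite nets of coefficients and of test functions, together with $\|\Gamma a\|\le2|a|$, give uniformity at the cost of a prefactor independent of $N$. Statement (A3) is the usual bound on the norm of a Gaussian $|\mathcal I|\times(d+m)$ matrix.

**Proof of Lemma 3.3.** For a fixed input word, the states of the two trajectories are adapted, so (A1) applies. On $\Omega_N$ the trajectories are Lipschitz in the input word, with a constant independent of $N$. A finite net of words completes the proof. $\square$

**Proof of Lemma 3.4.** Put $\varepsilon_1=\min(1,\varepsilon/(8g^2))$, $c_1=c_{\varepsilon_1}$ and

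$$\tau=\frac{(\varepsilon/2)^{p/2}}{(p+1)\kappa^p}.$$

Split the neurons into $p^2$ blocks of size at most $\lceil N/p^2\rceil$. Choose a $\tau$-net of the unit vectors supported in each block, and let $\mathcal E$ be the union of these nets. Since $\log(3/\tau)=O(p)$, we have $|\mathcal E|\le e^{c_1N/4}$ for $p$ and then $N$ large.

A *pattern* consists, for each $t\in(s,s+p]$, of a set of at most $\theta N$ neurons and a value in $\tau\mathbb Z\cap[0,1]$ for each of them. Choose $\theta\le\varepsilon_1/4$ so small that there are at most $e^{c_1N/4}$ patterns. Put $\rho=\tau\theta^{1/2}/(2\kappa^p)$.

Fix an input word $u^\circ$, a pattern, and $\zeta_s\in\mathcal E$. Let $h^\circ_t$ and $\hat v^\circ_t$ belong to the trajectory started at $\mathbf 1$ with input $u^\circ$. Let $\tilde D_t$ be $\operatorname{diag}\phi'(h^\circ_t)$ with entries overwritten according to the pattern, and put $\zeta_t=\tilde D_tW\zeta_{t-1}$. The states of the trajectory, followed by the vectors $\zeta_t$, are adapted. So (A2) and (A3) give

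$$\|\zeta_t\|^2\le\big(\chi(\hat v^\circ_t)+\varepsilon/4\big)\|\zeta_{t-1}\|^2\qquad(s<t\le s+p)$$

outside an event of probability at most $pe^{-c_1N}$. By a union bound, this holds w.o.p. for all patterns, all of $\mathcal E$, and all $u^\circ$ in any fixed finite net of words.

Use Lemmas 3.2(ii) and 3.3, and take $L$ large and the net fine. Then every input $\mathbf u$ under consideration has a word $u^\circ$ in the net with two properties. First, $\chi(\hat v^\circ_t)\le\chi_t(\mathbf u)+\varepsilon/4$ for $s<t\le s+p$. Second, the vectors $h_t$ of the two trajectories started at $\mathbf 1$ differ by at most $\rho$.

Let $\|z-\Phi_{0,s}(\mathbf 1)\|\le\rho$. Along the trajectory of $z$ we have $\|h_t-h^\circ_t\|\le2\kappa^p\rho$ for $s<t\le s+p$. So at each time the slopes $\phi'$ differ by more than $\tau$ on at most $\theta N$ neurons. Hence some pattern makes every $\tilde D_t$ lie within $\tau$, in operator norm, of the matrix of slopes along this trajectory.

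Consequently, every unit vector $\zeta$ supported in one block satisfies

$$\|D\Phi_{s,s+p}(z)\,\zeta\|\le\prod_t(\chi_t+\varepsilon/2)^{1/2}+(p+1)\kappa^p\tau\le2\prod_t(\chi_t+\varepsilon/2)^{1/2}.$$

Split a general vector into its $p^2$ blocks and apply Cauchy–Schwarz. This gives $\|D\Phi_{s,s+p}(z)\|^2\le4p^2\prod_t(\chi_t+\varepsilon/2)$. Since $\chi_t\le g^2$, the right side is at most $\prod_t(\chi_t+\varepsilon)$ for large $p$. $\square$

## Appendix B. Jacobians along arbitrary trajectories

**Proof of Lemma 3.5.** The first quantity in the lemma is the maximum of $N^{-1}\operatorname{tr}D_0(JJ^T-\Pi I)$ over diagonal sign matrices $D_0$.

*Deterministic diagonals.* Take deterministic sequences $D_0,\dots,D_n$. After passing to a subsequence, their joint empirical law converges. By Wick's formula, normalised traces of words in $W$, $W^T$ and these matrices converge in probability to sums over the non-crossing pairings that match each $W$ with a $W^T$. In other words, $W$ is asymptotically circular and free from the diagonal matrices (see [21]).

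Between two matched letters there are equally many letters $W$ and $W^T$. In the words $D_0JJ^T$ and $(J^TJ)^k$, this forces matched letters to occupy the same position in $J$. So the limits are the same as if the $n$ factors $W$ were independent. In particular, $N^{-1}\operatorname{tr}D_0(JJ^T-\Pi I)\to0$. Also, the spectral law of $J^TJ$ converges to the free multiplicative convolution of the laws of the $D_t^2$ and of $n$ copies of the limit law of $W^TW$. If $\Pi\to0$ the second bound is trivial, so assume that $\Pi$ has a positive limit, again written $\Pi$.

We use the $S$-transform, as was done for feedforward networks in [23]. For a nonzero bounded variable $U\ge0$, put $y(\beta)=\mathbb E[\beta U/(1+\beta U)]$. The transform is determined by

$$\beta=\frac{y\,S(-y)}{1-y}.$$

It is multiplicative under free multiplicative convolution [22]. For the limit law of $W^TW$ it equals $1/(g^2(1-y))$. In general $S(-y)\ge1/\mathbb EU$, by Jensen's inequality. So for the limit law of $J^TJ$,

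$$\beta\Pi\ge y(1-y)^{-n-1}\ge ye^{ny}.$$

This gives $ny\le\log(1+n\beta\Pi)$. The derivative of $\mathbb E\log(1+\beta U)$ in $\beta$ is $y(\beta)/\beta$, and integrating gives the second bound in the limit.

*All diagonals.* By the subsequence argument, the following holds for large $N$ and every deterministic choice of $D_0,\dots,D_n$. The set $\mathcal A$ of matrices $W$ with $\|W\|\le\kappa$ that satisfy the trace bound and the determinant bound with tolerance $\varepsilon/3$ has probability at least $1/2$.

On $\{\|W\|\le\kappa\}$, both functionals are Lipschitz in $W$ for the norm $\|\cdot\|_2$, and Lipschitz in the $D_t$ for the operator norm, with constants independent of $N$. By Gaussian isoperimetry, $W$ lies within $\|\cdot\|_2$-distance $\delta$ of $\mathcal A$ outside an event of probability at most $e^{-\delta^2N^2/(2g^2)}$. A $\delta$-net of the diagonal matrices has only $e^{O(N)}$ points. A union bound, with $\delta$ small, completes the proof. $\square$
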